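# Nilpotent descent on average: monogenic pure fields, Fermat curves and quadratic twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of solutions of a Galois embedding problem with nilpotent kernel, under arbitrary conditions on inertia and Frobenius at the ramified primes. The bound is the one predicted by local masses, up to a factor (log X)^ε. We deduce four unconditional results:

- an asymptotic formula for the number of monogenic pure fields of each odd prime degree;
- for every n ≥ 3, 100% of the everywhere locally soluble curves axⁿ+byⁿ+czⁿ=0 have no rational point;
- 100% of the quadratic twists of any hyperelliptic curve of genus at least 2 have only trivial rational points;
- the upper bound in Malle's conjecture for all nilpotent groups over ℚ, with the predicted power of log X up to ε.

## 1. Results

### 1.1 Monogenic pure fields

A number field K is *monogenic* if O_K=ℤ[α] for some α. Equivalently, its index form represents ±1 over ℤ. It has *no local obstruction* if, for one choice of sign, this equation is soluble over every ℤ_p.

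Scofield and Smith [SS] classify the common index divisors of pure fields ℚ(a^{1/n}). They construct non-monogenic pure fields without such divisors, but these examples still have a local obstruction. Alpöge, Bhargava and Shnidman [ABS] show that a positive proportion of cubic fields, and of quartic fields, are non-monogenic with no local obstruction. For pure fields, density results are known for squarefree radicands [ND] and for ℚ((k²m)^{1/3}) with k fixed [AN]. These subfamilies contain 0% of the pure fields of odd prime degree, ordered by discriminant.

**Theorem 1.** Let ℓ be an odd prime and ε>0.

(a) The number of monogenic pure fields of degree ℓ with |disc K| ≤ X, up to isomorphism, is
$$\frac{6}{\pi^2(\ell+1)\,\ell^{1/(\ell-1)}}\,X^{1/(\ell-1)}+O\big(X^{1/(\ell-1)}(\log X)^{-1/\ell+\varepsilon}\big).$$
Outside a set bounded by the error term, they all have O_K=ℤ[a^{1/ℓ}] for some a.

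(b) Ordered by discriminant, 100% of the pure fields of degree ℓ with no local obstruction are not monogenic.

### 1.2 Fermat curves

Koymans, Paterson, Santens and Shute [KPSS], following Browning and Dietmann [BD], count the coprime triples with |a|,|b|,|c| ≤ X for which axⁿ+byⁿ+czⁿ=0 is everywhere locally soluble. The number is asymptotic to C_nX³(log X)^{3α_n−3}, where C_n>0 and α_n is the average of 1/gcd(n,u−1) over u∈(ℤ/n)^×. To my knowledge this was also the best unconditional upper bound for the number of such curves with a rational point. Assuming the abc conjecture, Dietmann and Marmon [DM] showed that for n ≥ 6 almost all of the locally soluble curves have none.

**Theorem 2.** Let n ≥ 3. Put β₃=1/3, β₆=1/6, and β_n=0 otherwise. The number of integer triples with |a|,|b|,|c| ≤ X for which axⁿ+byⁿ+czⁿ=0 has a point in ℙ²(ℚ) is
$$O_{n,\varepsilon}\big(X^3(\log X)^{3\beta_n-3+\varepsilon}\big).$$

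Since α₃=2/3, α₆=1/3 and α_n>0, the Hasse principle fails for 100% of the locally soluble curves, for every n ≥ 3.

### 1.3 Quadratic twists

**Theorem 3.** Let f∈ℚ[x] be separable of degree at least 5. There is δ>0 such that the number of squarefree d with |d| ≤ X for which dy²=f(x) has a rational solution with y≠0 is O(X(log X)^{−δ}).

Granville [Gr] conjectured a power saving, and deduced one from abc in genus at least 3. For a class of hyperelliptic curves, A. Smith proved that 100% of twists have at most three rational points [Sm, II, Theorem 3.8]. If deg f is odd, every twist is everywhere locally soluble.

### 1.4 Malle's conjecture

Let P≠1 be a transitive permutation group. The index of an element is the degree minus its number of cycles. Let a be the least index of a nontrivial element. Let b be the number of conjugacy classes of cyclic subgroups generated by an element of index a. Malle's conjecture predicts about cX^{1/a}(log X)^{b−1} fields with group P and discriminant at most X.

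**Theorem 4.** If P is nilpotent, the number of such fields is O(X^{1/a}(log X)^{b−1+ε}).

The earlier bounds for general nilpotent groups [KM, Kl, KP] lose X^ε or a power of log X. For regular P, Koymans and Pagano [KP] obtain the exponent b−1, with no ε, when the elements of least index commute with one another.

### 1.5 The counting theorem

Let G be a finite group, N a nilpotent normal subgroup, and ρ: G_ℚ→G/N a surjection. All homomorphisms are continuous. Let e be a positive integer divisible by |G| and by every prime ramified in ρ.

For p∤e, a *tame pair at p* is a pair (τ,σ) in G_ℚ such that, for some place of ℚ̄ above p, σ is a Frobenius element and τ is an inertia element with τ(p^{1/e})=exp(2πi/e)p^{1/e}.

Fix any subsets 𝓛₁,…,𝓛_r of N×G, and put b_c=|𝓛_c|/|G|.

**Theorem 5.** Let A,ε>0. Suppose that X ≥ 3, that 1 ≤ X₁,…,X_r ≤ X, and that s ≤ (log X)^A is a positive integer. Consider the tuples (φ,m₁,…,m_r) such that:

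- 1 ≤ m_c ≤ X_c, and m=m₁⋯m_r is squarefree and prime to es;
- φ: G_ℚ→G is a surjective lift of ρ, unramified at the primes not dividing esm;
- (φ(τ),φ(σ))∈𝓛_c for every tame pair at every prime p | m_c.

Their number is
$$\ll(\log X)^{\varepsilon}\prod_{c=1}^r X_c(\log 2X_c)^{b_c-1},$$
uniformly in s, X and the X_c. The implied constant is ineffective.

As in [KP], we parametrize φ by its values on inertia. The new device is to write each Frobenius element as a *random* word in inertia generators. The word can be evaluated on any assignment of inertia values, whether or not that assignment comes from a number field. We prove that these evaluations equidistribute by differencing over cubes of primes, an idea from Smith's work [Sm].

## 2. Proof of Theorem 5

We may assume that X is large and ε<1. Let κ ≥ 1 bound the nilpotency class of N, and put
$$L=\log X,\quad D=|G|^{4^\kappa},\quad \eta=\frac{\varepsilon}{2r|N|},\quad z=\exp(L^\eta),\quad \delta=L^{-B}.$$
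Here B is a large constant, fixed in §2.4, with es ≤ L^{B/3}.

A *block* is the set of primes in an interval (z(1+δ)^i, z(1+δ)^{i+1}] ⊂ [1,2X], where i ≥ 0. We write avg for an average over a finite set, and 𝔼 for expectation over the random choices of §2.2.

### 2.1 Chebotarev's theorem

Fix 0<ε₀<1. A nontrivial Galois field E/ℚ is *bad* if some faithful irreducible character θ of its Galois group satisfies
$$\Big|\sum_{p\le H}\theta(\mathrm{Frob}_p)\Big|\ge \frac{H}{\log H}\exp(-c\sqrt{\log H})$$
for some H ≥ (log|disc E|)^{2+[E:ℚ]/(2ε₀)}. Here c=min(√ε₀/18, 1/(29√[E:ℚ])), and ramified primes are omitted. Lemke Oliver and Smith [LOS, Theorem 1.9] prove that at most Y^{ε₀+o(1)} bad fields have degree at most D and discriminant at most Y.

Let R(E) be the product of the primes ramified in E. In degree at most D we have |disc E| ≪ R(E)^D. Take ε₀=1/(20D), and let 𝓡 be the set of values R(E)>L^B for bad fields E of degree at most D. Then
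$$\#(\mathcal R\cap[1,Y])\ll Y^{1/10}.\tag{1}$$

**Lemma 6.** Let E/ℚ be Galois of degree at most D, with log R(E) ≪ L. Suppose no element of 𝓡 divides R(E). Let f be a class function on Gal(E/ℚ) with mean zero and |f| ≤ 1. For every block J of primes unramified in E,
$$\operatorname{avg}_{p\in J}f(\mathrm{Frob}_p)\ll\exp(-L^{\eta/3}).$$

*Proof.* A nontrivial irreducible character is faithful on the Galois group of a subfield E′. We claim that its sum over p ≤ H is O(H exp(−c′√log H)) for all H ≥ z, with c′>0 fixed.

If E′ is not bad, this holds by definition. If E′ is bad, then R(E′) ≤ L^B, so |disc E′| is at most a fixed power of log H. The claim then follows from the effective Chebotarev theorem [LO], together with the bounds of Stark [St] and Siegel for an exceptional zero.

A block with endpoint H contains ≫ δH/log H primes. Differencing gives the lemma. ∎

Call n *clean* if gcd(n,R)<R^{1/3} for every R∈𝓡. Divisors of clean integers are clean. Since each R∈𝓡 is squarefree and exceeds L^B,

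(2) if n₀ and n₁ are clean, then no element of 𝓡 divides es·n₀n₁.

### 2.2 A random presentation

Let 𝒫 be the set of primes p ≤ 2X with p∤e, and let F be the field cut out by ρ. Let Ω be the compositum of F and the fields cut out by all lifts of ρ that are unramified outside e and 𝒫. By Hermite's theorem, 𝒢=Gal(Ω/ℚ) is finite. Its exponent divides e, and 𝒩=Gal(Ω/F) is nilpotent.

For each p∈𝒫 independently, conjugate a fixed tame pair by a Haar-random element of G_ℚ. Replace its first entry by a power that restores the normalization. Call the resulting tame pair (τ_p,σ_p). In 𝒢, the element τ_p generates an inertia group at p, and σ_p is uniformly distributed in a conjugacy class.

Let Ω₁ be the largest subfield of Ω that is abelian over F and unramified outside e. It is a compositum of cyclic extensions of F of degree at most e. By Hermite's theorem its degree is therefore bounded independently of X. Fix a set Σ⊂𝒢 of representatives for Gal(Ω₁/ℚ).

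The subgroup 𝒢′ generated by Σ and the τ_p is all of 𝒢. Indeed, 𝒢′ surjects onto 𝒢/𝒩, so the image of 𝒢′∩𝒩 in 𝒩^{ab} is stable under conjugation by 𝒢. This image therefore contains every inertia group above 𝒫. It also surjects onto Gal(Ω₁/F), so it equals 𝒩^{ab}. As 𝒩 is nilpotent, 𝒢′ contains 𝒩.

Let 𝔉 be the free profinite group on Σ and on symbols t_p, p∈𝒫. Sending t_p to τ_p gives a surjection π: 𝔉→𝒢. Given the tame pairs, choose independent Haar-random elements
$$w_p\in\pi^{-1}(\sigma_p)\qquad(p\in\mathcal P).$$

**Lemma 7.** Let Q⊂𝒫 and n=e∏_{q∈Q}q. Suppose that log n ≪ L and that no element of 𝓡 divides n. Let Ψ: 𝔉→ℂ have Haar mean zero, with |Ψ| ≤ 1. Suppose Ψ factors through a surjection θ: 𝔉→H, where |H| ≤ D and θ(t_p)=1 for p∉Q. Then for every block J disjoint from Q,
$$\mathbb E\,\big|\operatorname{avg}_{p\in J}\Psi(w_p)\big|\ll\exp(-L^{\eta/3}).$$

*Proof.* Condition on the τ_q with q∈Q. Let 𝒢_Q be the quotient of 𝒢 by all inertia groups above 𝒫∖Q. The map 𝔉→𝒢_Q is now determined. Its kernel is generated by ker π and the conjugates of the t_p with p∉Q.

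Hence θ(ker π) is determined. So is the identification of H/θ(ker π) with Gal(E/ℚ), for a field E with R(E) | n.

For p∈J, the elements θ(w_p) are independent. Each is uniformly distributed on the preimage in H of the Frobenius class of p. Thus the conditional expectation of Ψ(w_p) is f(Frob_p), for a class function f of mean zero. The conditional variance of the average is at most 1/|J|. Now apply Lemma 6. ∎

### 2.3 Differences in a free group

For a free generator t, let ν_t be the endomorphism of 𝔉 that kills t and fixes the other generators. Put
$$\partial_t w=w\,\nu_t(w)^{-1}.$$
Each ν_t commutes with every ν_{t′} and every ∂_{t′}, and ν_t∂_t w=1.

For distinct generators t₁,…,t_k and T⊂{1,…,k}, let ν_T=∏_{a∈T}ν_{t_a}. By induction there is a word W_k, independent of w, such that
$$\partial_{t_1}\cdots\partial_{t_k}w=w\cdot W_k\big((\nu_Tw)_{T\ne\emptyset}\big).\tag{3}$$

For a normal subgroup M of G, put M₀=G, M₁=M, and M_{k+1}=[M_k,M] for k ≥ 1. The next lemma is a form of the Lazard–Leibman theorem on polynomial maps.

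**Lemma 8.** If ι: 𝔉→G is a homomorphism with ι(t₁),…,ι(t_k)∈M, then ι(∂_{t₁}⋯∂_{t_k}w)∈M_k for every w.

*Proof.* Send w to the function U↦ι(ν_{U^c}w) on subsets U of {1,…,k}. This is a homomorphism to a power of G.

Let C_T be the group of functions that equal a constant g∈M_{|T|} when U⊃T, and equal 1 otherwise. Every free generator maps into C_∅ or into some C_{{a}}. Since [M_i,M_j]⊂M_{i+j}, we have [C_T,C_{T′}]⊂C_{T∪T′}.

Order the sets T by nondecreasing size. Each final segment of the list of groups C_T generates a normal subgroup of the group generated by them all. So every element of that group is an ordered product ∏c_T with c_T∈C_T.

The function attached to ∂_{t₁}⋯∂_{t_k}w is trivial at every proper subset U. Evaluating at these subsets in order gives c_T=1 for each proper T. The remaining factor takes values in M_k. ∎

### 2.4 Boxes

A lift φ is determined by its values on Σ and on the τ_p, and the latter values lie in N. So there are O(|N|^{ω(sm)}) choices of φ for given m₁,…,m_r. Also |N|^{ω(s)}=L^{o(1)}. For squarefree d, the number of tuples with d | m is therefore
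$$\ll L^{C}\,\frac{(r|N|)^{\omega(d)}}{d}\prod X_c,$$
where C=2r|N|+1. We discard three sets of tuples.

1. Those with ω(m)>B log L. Inserting the weight 2^{ω(m)−B log L} shows that there are O(L^{C−B log 2}∏X_c) of them.
2. Those for which m has two prime factors p<p′ in one block. Since ∑1/(pp′) ≪ δ log L, there are O(L^{C+1−B}∏X_c) of them.
3. Those for which m is not clean. Sum the bound above over d | R with d ≥ R^{1/3} and R∈𝓡. By (1), there are O(L^{C−B/5}∏X_c) of them.

Fix B so large that all three bounds are O(L^{−r}∏X_c), which is acceptable.

For a remaining tuple, give each prime p | m_c the *label* (c,φ(τ_p)). For each label, list its primes greater than z in increasing order.

- If there are at most κ+1, call them all *fixed*.
- Otherwise call the first *fixed*, the next κ *probes*, and the rest *tests*.

The primes p ≤ z dividing m, and the primes of 𝒫 dividing s, are also called fixed. Let m_fix be the product of the fixed primes dividing m.

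The *box* of the tuple records:

- the restriction of φ to Σ;
- the fixed primes, their values φ(τ_p), and their labels where defined;
- the block J_i, the label (c_i,g_i) and the role of each probe and test. We index these by i∈V.

The blocks J_i are distinct and contain no fixed prime, and |V| ≤ B log L. A tuple is determined by its box and a point q=(q_i)∈∏J_i. We consider all boxes that arise for at least one choice of tame pairs. This collection is not random.

For a box and *any* q∈∏J_i, define ι_q: 𝔉→G as follows. It takes the recorded values on Σ and at the fixed primes, sends t_{q_i} to g_i, and kills all other generators. Define ι_∅ in the same way, except that it also kills the t_{q_i}. Every g_i is also the value at a fixed prime, so **ι_∅ is surjective**.

Put A_i={h∈G : (g_i,h)∈𝓛_{c_i}}, which is nonempty. Let U be the number of q∈∏J_i such that

- m_fix times the product of the probes is clean, and
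- ι_q(w_{q_j})∈A_j for every test j.

If q comes from an actual tuple, then ι_q=φ∘π, so ι_q(w_p)=φ(σ_p). Thus U bounds the number of tuples in the box. The total number of tuples is not random, so it suffices to bound the sum of 𝔼U over all boxes.

### 2.5 Equidistribution in a box

**Proposition 9.** Uniformly in the box,
$$\mathbb E\,U\le\Big(\prod_{j\text{ test}}\frac{|A_j|}{|G|}+O\big(\exp(-L^{\eta/4})\big)\Big)\prod_{i\in V}|J_i|.$$

*Proof.* Let M⊂N be the normal closure in G of the g_i. Then M_{κ+1}=1.

**Decomposition.** Average the indicator function of A_j over the cosets of M₀,M₁,…,M_{κ+1}, and take successive differences. Expand these differences in characters of the abelian groups M_k/M_{k+1}, for k ≥ 1. This writes the indicator as the constant |A_j|/|G| plus O(1) functions u with |u| ≤ 1, each of one of the following kinds.

- *Level 0:* u factors through G/M and has mean zero.
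- *Level k, for 1 ≤ k ≤ κ:* u(hg)=χ(h)u(g) for all h∈M_k, where χ is a nontrivial character of M_k/M_{k+1}.

Expand the product over the tests. The product of the constants contributes at most the main term. There are L^{O(1)} other terms, each of the form
$$S=\operatorname{avg}_q\ \mathbf 1_{\rm clean}\prod_j u_j\big(\iota_q(w_{q_j})\big).$$
Here 1_clean depends only on the probes. Let k be the highest level occurring, attained at j=j₀, and write p=q_{j₀}. Every u_j factors through G/M_{k+1}.

**The case k=0.** We have ι_q≡ι_∅ modulo M, so only the factor u_{j₀} depends on p. Apply Lemma 7 to Ψ=u_{j₀}∘ι_∅, with Q the set of fixed primes. Its hypotheses hold by (2) and the surjectivity of ι_∅. Hence 𝔼|S| ≪ exp(−L^{η/3}).

**The case k ≥ 1.** Let χ be the character belonging to u_{j₀}. The group M_k/M_{k+1} is generated by iterated commutators [h₁,…,h_k], where each h_a is a G-conjugate of some g_i. Choose one with
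$$\chi([h_1,\dots,h_k])\ne1.$$
Each label occurring in V has κ probes. So there are distinct probes i₁,…,i_k with g_{i_a} conjugate to h_a.

Write x_a=q_{i_a} and x=(x₁,…,x_k). Freeze all coordinates except x and p. Put ∂_x=∂_{t_{x₁}}⋯∂_{t_{x_k}}. Let ι_x agree with ι_∅, except that it sends t_{x_a} to g_{i_a}.

By Lemma 8, ι_q(∂_xw)∈M_k. Lemma 8 with k+1 generators shows that killing one further generator whose value lies in M does not change this element modulo M_{k+1}. Repeating this gives
$$\iota_q(\partial_xw)\equiv\iota_x(\partial_xw)\pmod{M_{k+1}}.$$
By (3), u_{j₀}(ι_q(w_p)) is therefore χ(ι_x(∂_xw_p)) times a function of the elements ι_q(ν_Tw_p), T≠∅. Each of these elements is independent of at least one x_a.

For j≠j₀, apply (3) and Lemma 8 with the k+1 generators t_{x₁},…,t_{x_k},t_p. They show that u_j(ι_q(w_{q_j})) is a function of fewer than 2^{k+1} elements of G. Each of these elements is independent of at least one of x₁,…,x_k,p.

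Split the average according to the values of all these elements. There are at most |G|^{2^{k+1}|V|}=L^{O(1)} pieces. Up to a constant of modulus at most 1, each piece is
$$S'=\operatorname{avg}_{x,p}\ \chi\big(\iota_x(\partial_xw_p)\big)\,\beta_0(x)\prod_{a=1}^k\beta_a(x,p).$$
The functions β take values in {0,1}, and β_a is independent of x_a. Moreover β₀(x)=0 unless m_fix·x₁⋯x_k is clean, in which case we call x clean.

Apply the Cauchy–Schwarz inequality k times, doubling x₁,…,x_k in turn. This removes β₁,…,β_k and gives
$$|S'|^{2^k}\le\operatorname{avg}_{x^0,x^1}\ \mathbf 1_{x^0,\,x^1\text{ clean}}\ \big|\operatorname{avg}_p\Psi_{x^0,x^1}(w_p)\big|,\tag{4}$$
where x^ω=(x₁^{ω₁},…,x_k^{ω_k}) and
$$\Psi_{x^0,x^1}(w)=\prod_{\omega\in\{0,1\}^k}\chi\big(\iota_{x^\omega}(\partial_{x^\omega}w)\big)^{(-1)^{|\omega|}}.$$
The right side of (4) depends neither on the piece nor on the frozen coordinates.

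Pairs with x_a⁰=x_a¹ for some a contribute O(z^{−1/2}). Fix any other clean pair, and write Ψ=Ψ_{x⁰,x¹}. By (3), Ψ factors through the product of the 4^k homomorphisms ι_{x^ω}∘ν_T. This product has image of order at most D. It kills t_{p′} unless p′ is fixed or is a coordinate of x⁰ or x¹. By (2), this set of primes is admissible as Q in Lemma 7.

It remains to show that Ψ has mean zero. Since ι_∅ is surjective, there are words v_a, in Σ and the generators at fixed primes, such that ι_∅(v_a) conjugates g_{i_a} to h_a. Put
$$v=\big[v_1t_{x_1^0}v_1^{-1},\dots,v_kt_{x_k^0}v_k^{-1}\big].$$
Then ι_{x⁰}(v)=[h₁,…,h_k]. Each of the other homomorphisms ι_{x^ω}∘ν_T kills some t_{x_a⁰}, and hence kills v. By (3),
$$\Psi(vw)=\chi([h_1,\dots,h_k])\,\Psi(w)\quad\text{for all }w.$$
So Ψ has mean zero.

By Lemma 7, the right side of (4) has expectation O(exp(−L^{η/3})). Jensen's inequality gives 𝔼|S| ≪ L^{O(1)}exp(−2^{−k}L^{η/3}). Summing over the terms proves the proposition. ∎

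### 2.6 Summation

Put λ(c,g)=#{h : (g,h)∈𝓛_c}/|G|, so that ∑_gλ(c,g)=b_c. Every label that occurs has λ ≥ 1/|G|. The product in Proposition 9 is thus at least L^{−O(1)}, and it absorbs the error term. Only O(1) primes above z are not tests, so we may insert their factors λ at a bounded cost.

A box together with a point q gives labelled squarefree integers
$$m'_c\le(1+\delta)^{|V|}X_c\le2X_c.$$
These labelled integers, together with the values on Σ and at the primes of s, determine the box and q. Therefore
$$\sum_{\rm boxes}\mathbb E\,U\ll|N|^{\omega(s)}\prod_c\sum_{m\le2X_c}h_c(m).$$
Here h_c is multiplicative and supported on squarefree integers, with h_c(p)=|N| for p ≤ z and h_c(p)=b_c for p>z.

For any such nonnegative function h that is bounded on primes, [HT, Theorem 01] gives
$$\sum_{m\le Y}h(m)\ll\frac{Y}{\log Y}\prod_{p\le Y}\Big(1+\frac{h(p)}p\Big)\qquad(Y\ge2).\tag{5}$$
So the c-th sum is O(X_c(log 2X_c)^{b_c−1}L^{η|N|}). Since rη|N|=ε/2, Theorem 5 follows. ∎

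## 3. Proof of Theorem 1

Let K=ℚ(θ), where θ^ℓ=a and a>1 is ℓ-th-power-free. Let m be the product of the primes p≠ℓ dividing a. Classically [We], |disc K|=ℓ^ν m^{ℓ−1}, where

- ν=2ℓ−1 if ℓ | a;
- ν=ℓ−2 if a^{ℓ−1}≡1 mod ℓ²;
- ν=ℓ otherwise.

Put Y=X^{1/(ℓ−1)}, so that m ≤ Y.

### 3.1 Two primes of m have different exponents in a

Let G̃ be the group of triples (w,v,f), where w∈(ℤ/ℓ²)^×, v∈𝔽_ℓ, and f: 𝔽_ℓ→𝔽_ℓ is any function. We view G̃ as a subgroup of (ℤ/ℓ²)^××Sym(𝔽_ℓ²) through the action
$$(i,j)\mapsto(wi+v,\ wj+f(i)).$$
The subgroup Ñ defined by w=1 is the wreath product C_ℓ≀C_ℓ. Its abelianization is 𝔽_ℓ², through the map (1,v,f)↦(v,∑_i f(i)). The elements (1,0,constant) form a normal subgroup Z of G̃ of order ℓ, which lies in the kernel of this map. Put G=G̃/Z and N=Ñ/Z, and let ρ be the cyclotomic character modulo ℓ².

Let 𝓛̃ be the set of pairs (g,h)∈Ñ×G̃ such that
$$g=(1,v,f),\qquad v\ne0,\qquad \textstyle\sum_i f(i)=-1,\qquad hgh^{-1}=g^{w(h)}.$$
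There are (ℓ−1)ℓ^{ℓ−1} such elements g. Each is an ℓ²-cycle, and g^ℓ generates Z. The centralizer of an ℓ²-cycle in Sym(𝔽_ℓ²) has order ℓ². So for given g and w(h) there are at most ℓ² choices of h. Hence |𝓛̃| ≤ (ℓ−1)|G̃|.

Since Z=⟨g^ℓ⟩, the set 𝓛̃ is stable under multiplication by Z×Z. Its image 𝓛⊂N×G therefore satisfies
$$\frac{|\mathcal L|}{|G|}=\frac{|\tilde{\mathcal L}|/\ell^2}{|\tilde G|/\ell}\le1-\frac1\ell.$$

Now suppose that K is monogenic. Then its different is principal, say (ξ). Let ζ=exp(2πi/ℓ) and θ_i=ζ^iθ. Let ξ_i be the corresponding conjugates of ξ, and choose r_i with r_i^ℓ=ξ_i.

The Galois action on μ_{ℓ²} and on the ℓ² pairs (θ_i,ζ^jr_i) defines φ̃: G_ℚ→G̃. It is unramified outside ℓm, because a and ξ are units there.

Let p | m, and let τ be an inertia element at p with τ(p^{1/ℓ})=ζp^{1/ℓ}. Write φ̃(τ)=(1,v,f). Then v=v_p(a). Also (∏r_i)^ℓ=±disc K has valuation ℓ−1 at p, so ∑f(i)=−1. By the tame relation, φ̃ sends every tame pair at p into 𝓛̃.

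Two primes with different exponents give independent vectors (v,−1) and (v′,−1) in N^{ab}. As N is nilpotent, the induced map φ: G_ℚ→G is surjective. It determines K, through the action on the index i.

Apply Theorem 5 with r=s=1, taking m₁ to be the part of m prime to e. It bounds the number of monogenic fields in this case by O(Y(log Y)^{−1/ℓ+ε}).

### 3.2 All primes of m have the same exponent

After changing the radicand, a=ℓ^jm with 0 ≤ j<ℓ. The discriminant formula gives [O_K:ℤ[θ]]=ℓ^u. Here u=(j−1)(ℓ−1)/2 if j ≥ 1. If j=0, then u=1 when a^{ℓ−1}≡1 mod ℓ², and u=0 otherwise. In particular, either u=0 or ℓ∤u.

Suppose that u≠0 and O_K=ℤ[α]. We use the local argument of [SS, §6] and [ND]. Write α=∑x_iθ^i with x_i∈ℤ[1/ℓ]. The powers of α−x₀ have determinant ±ℓ^{−u} with respect to the powers of θ. Modulo a prime p | m, this matrix is triangular, with determinant x₁^{ℓ(ℓ−1)/2}.

Hence ℓ is an ℓ-th power modulo every prime dividing m. By Chebotarev's theorem for x^ℓ−ℓ, such primes have density 1−1/ℓ. By (5), there are O(Y(log Y)^{−1/ℓ}) such m.

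The fields with u=0 are monogenic. They correspond bijectively to the squarefree a>1 with a^{ℓ−1}≢1 mod ℓ², and they have |disc K|=ℓ^ℓa^{ℓ−1}. These a have density (6/π²)·ℓ/(ℓ+1), with error O(√Y) in the count. This proves (a).

### 3.3 Fields with no local obstruction

By (a), it suffices to show that the number of these fields, divided by Y, tends to infinity.

Let ab be squarefree with ℓ | a, and now let θ^ℓ=ab^{ℓ−1}. Put ω_i=θ^i/b^{i−1} for 1 ≤ i<ℓ. The element θ is Eisenstein at the primes of a, and ω_{ℓ−1} is Eisenstein at the primes of b. Also ω_{ℓ−1}^i=a^{i−1}ω_{ℓ−i}. So 1,ω₁,…,ω_{ℓ−1} is an integral basis, as in [SS]. Its index form I satisfies
$$I(x\omega_1)=(x^\ell b^{\ell-2})^{(\ell-1)/2},\qquad I(x\omega_{\ell-1})=(-x^\ell a^{\ell-2})^{(\ell-1)/2}.$$
Thus I represents 1 over ℤ_p whenever a or b is an ℓ-th power in ℤ_p^×. This is automatic if p≢0,1 mod ℓ.

If p∤ab, then I is a product of non-proportional linear forms over the algebraic closure of 𝔽_p. So I−1 is absolutely irreducible, by Eisenstein's criterion applied to its homogenization. The Lang–Weil bound and Hensel's lemma then solve I=1 over ℤ_p for all such p>p₀, where p₀ depends only on ℓ.

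Let T consist of ℓ and the primes p ≤ p₀ with p≡1 mod ℓ. In each class of the finite group ∏_{p∈T}ℤ_p^×/(ℤ_p^×)^ℓ, choose ℓ primes congruent to −1 mod ℓ. Let 𝒮 be the set of chosen primes. By Kummer theory and Chebotarev's theorem, a positive density of primes q≡1 mod ℓ, q>p₀, have the following property: the ℓ chosen primes of each class represent all of 𝔽_q^×/(𝔽_q^×)^ℓ.

Fix such a q. Take a′b′ squarefree, with no prime factor in 𝒮 and none congruent to 0 or 1 mod ℓ. Put a=ℓqa′ and b=rb′, where r∈𝒮 is chosen so that b is an ℓ-th power at every prime of T∪{q}. The resulting field has no local obstruction.

Since 2(ℓ−2)/(ℓ−1) ≥ 1, Wirsing's mean value theorem gives ≫Y′ pairs (a′,b′) with a′b′ ≤ Y′. Each field arises O(1) times. So for large Y we obtain at least cY/q fields, with c>0 independent of q. Different q give different fields, and ∑1/q diverges. This proves (b). ∎

## 4. Specializing covers

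Let C/ℚ be a smooth, projective, geometrically connected curve. Let 𝒦/ℚ̄(C) be a finite Galois extension with group N, and suppose that 𝒦 is Galois over ℚ(C).

Choose a finite Galois extension 𝓕/ℚ(C) with 𝓕ℚ̄=𝒦. Let G be its group and F its constant field, so that G/N=Gal(F/ℚ). Let ρ be the restriction map.

Let Y/ℚ be the smooth projective curve with function field 𝓕. The set Y(ℚ̄) has commuting actions of G_ℚ on the left and G on the right. Let Y₀ be the geometric component given by the inclusion F⊂ℚ̄. Enlarging F, we assume that the ramification points of Y₀→C are defined over F.

For a ramification point Q∈Y₀, let I_Q be its stabilizer in N, and put
$$D_Q=\{g\in G: Qg=\sigma Q\text{ for some }\sigma\in G_{\mathbb Q}\}.$$
This is a subgroup with D_Q∩N=I_Q. Its image in Gal(F/ℚ) fixes the branch point below Q. For n∈N we have D_{Qn}=n^{−1}D_Qn.

Let x∈C(ℚ) be a point that is not a branch point, and choose P∈Y₀(ℚ̄) above it. The rule σP=Pφ(σ) defines a lift φ=φ_x of ρ. The following is standard; compare [KLN].

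**Lemma 10.** There is an integer e as in §1.5, independent of x, with the following property. For each tame pair (τ,σ) at a prime p∤e, either φ(τ)=1, or there is a ramification point Q∈Y₀ with φ(τ)∈I_Q and φ(σ)∈D_Q.

*Proof.* Choose e so that Y and the G-action extend to a smooth projective model over ℤ[1/e]. We may also arrange that the action is free outside the closure of the ramification points, and that these points have distinct reductions.

Reduce at the place defining the tame pair. Since τP≡P, the reduction of P is fixed by φ(τ). If φ(τ)≠1, it follows that P≡Q for a ramification point Q∈Y₀. For every σ′ in the decomposition group,
$$\sigma'Q\equiv\sigma'P=P\varphi(\sigma')\equiv Q\varphi(\sigma').$$
Hence σ′Q=Qφ(σ′), so φ(σ′)∈D_Q. Finally φ(τ)∈N, because p is unramified in F. ∎

## 5. Proof of Theorem 2

We use covers of ℙ¹ branched at three points, as Darmon and Granville do in [DG]. Let
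$$\Delta=\langle x,y\mid x^n,\ y^n,\ (xy)^n\rangle,$$
with lower central series γ_k. Since Δ^{ab}=(ℤ/n)², each Δ/γ_k is finite. Let n′ be the order of (ℤ/n)^×.

**Lemma 11.** If n∤6, then |γ_k/γ_{k+1}| is unbounded as k runs over the multiples of n′.

*Proof.* As Δ has two generators, |γ_{k+1}/γ_{k+2}| ≤ |γ_k/γ_{k+1}|². If the lemma were false, all these quotients would have bounded order. Then log[Δ:γ_k]=O(k). This bound passes to quotients of Δ, so we may replace n by a prime power divisor ℓ^v ≥ 4.

The commutator subgroup Δ′ is then the fundamental group of the Fermat curve of degree n, which has genus at least 3. So Δ′ surjects onto a free group Φ of rank 2.

Let 𝔞 and 𝔞′ be the augmentation ideals of 𝔽_ℓ[Δ] and 𝔽_ℓ[Δ′]. Since Δ/Δ′ is an ℓ-group of order n², we have 𝔞^{n²}⊂𝔞′𝔽_ℓ[Δ]. Thus g∈γ_{n²j} implies
$$g-1\in\mathfrak a'^{\,j}\mathbb F_\ell[\Delta]\cap\mathbb F_\ell[\Delta']=\mathfrak a'^{\,j}.$$
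Hence γ_{n²j} maps into the j-th mod-ℓ dimension subgroup Φ_j of Φ. By the theorems of Magnus and Witt on free Lie algebras, log[Φ:Φ_j] ≫ 2^j/j. This contradicts the linear bound. ∎

**The cover.** Take k divisible by n′, and put N=Δ/γ_{k+1}. Let 𝒦 be the largest Galois extension of ℚ̄(t) that is nilpotent of class at most k, unramified outside 0, 1, ∞, and has ramification indices dividing n. By the Riemann existence theorem its group is N. By maximality it is Galois over ℚ(t).

Apply §4, with μ_n, t^{1/n} and (1−t)^{1/n} in 𝓕. These radicals identify N^{ab} with μ_n². Put ζ=exp(2πi/n). The inertia groups above 0, 1, ∞ map isomorphically onto the subgroups generated respectively by
$$\epsilon_1=(\zeta,1),\qquad\epsilon_2=(1,\zeta),\qquad\epsilon_3=(\zeta^{-1},\zeta^{-1}).$$

For Q above the c-th branch point, let g_Q∈I_Q be the element mapping to ϵ_c. Let 𝓛_c be the union of the sets {g_Q}×D_Q over these Q.

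There are |N|/n such points Q, and |D_Q| ≤ n|G/N|. Suppose that Z⊂N is a subgroup central in G. Points in the same Z-orbit have the same g_Q and the same D_Q. Therefore
$$b_c\le[Z:Z\cap I_Q]^{-1}.\tag{6}$$

The group G acts on N^{ab} by the cyclotomic character. So it acts on γ_k/γ_{k+1}, a quotient of (N^{ab})^{⊗k}, by the k-th power of that character, which is trivial. Thus γ_k/γ_{k+1} is central in G. Since k ≥ 2, it meets each I_Q trivially.

- If n∤6, take Z=γ_k/γ_{k+1}. By Lemma 11, a suitable k makes the bound (6) as small as we wish.
- If n=3, take k=2. Then N is the Heisenberg group of order 27. Its centre Z gives b_c ≤ 1/3.
- If n=6, take k=2. Then N is the product of that Heisenberg group and μ₂². Its centre Z has order 12, is central in G, and meets I_Q in order 2. So b_c ≤ 1/6.

In every case we can arrange that b_c ≤ β_n+ε.

**The count.** Triples with abc=0 contribute O(X²). For the others, write
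$$|a|=a_0m_1,\qquad|b|=b_0m_2,\qquad|c|=c_0m_3,$$
where m₁m₂m₃ is the product of the primes p∤e with v_p(abc)=1.

The integer s=a₀b₀c₀ is squarefull away from e. So ∑s^{−2/3}, taken over all possible (a₀,b₀,c₀), converges. Triples with s>(log X)⁹ therefore contribute O(X³(log X)^{−3}). Among the rest, those with m₁=1 or m₂=1 contribute O(X²(log X)⁹).

Consider a remaining triple with a rational point (x:y:z). Valuations at the primes of m₁ and m₂ show that xyz≠0. Specialize at
$$t_0=-\frac{ax^n}{cz^n},\qquad 1-t_0=-\frac{by^n}{cz^n}.$$
For a tame pair at p∤e, the image of φ(τ) in N^{ab} is (ζ^{v_p(t₀)}, ζ^{v_p(1−t₀)}).

If p∤abc this image is trivial, so φ is unramified at p by Lemma 10. If p | m_i the image is ϵ_i, so the tame pair maps into 𝓛_i. Since m₁,m₂>1 and N is nilpotent, φ is surjective.

Apply Theorem 5 with (X₁,X₂,X₃)=(X/a₀, X/b₀, X/c₀). It gives O(s^{−1}X³(log X)^{3β_n−3+4ε}) triples for each (a₀,b₀,c₀). Summing, and renaming ε, proves Theorem 2. ∎

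## 6. Proof of Theorem 3

### 6.1 A general step

Let C be a curve as in §4, and let h∈ℚ(C) have odd order exactly at the points of a nonempty set 𝓑⊂C(ℚ̄). Let 𝒦 be the maximal abelian extension of ℚ̄(C) of exponent 2 that is unramified outside 𝓑. We use the notation of §4, with √h∈𝓕 and Γ=G/N, and we write N additively.

The inertia generators g_i∈N, i∈𝓑, satisfy the single relation ∑g_i=0. They span a subgroup N₀ of index 4^{genus(C)}. Each g_i negates √h.

Let x∈C(ℚ) be neither a zero nor a pole of h, and let d be the squarefree part of h(x). By Lemma 10, φ_x is ramified at a prime p∤e exactly when p | d.

Sort the points x by the image H of φ_x. There are finitely many possibilities for H. Put
$$M=H\cap N,\qquad W=\{i\in\mathcal B:g_i\in M\},\qquad M_W=\langle g_i:i\in W\rangle.$$
The set W is stable under Γ. We have two tools.

**Counting.** Let γ∈Γ fix i∈W. The elements of G above γ that lie in some D_Q, with Q above i, lie in a single coset of (1−γ)N+⟨g_i⟩. Let o(γ,i) be the order of the image of M_W in N/((1−γ)N+⟨g_i⟩). At most |M|/o(γ,i) of these elements belong to H.

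Apply Theorem 5 to the pair (H,M), with the local conditions given by Lemma 10. It bounds the number of d with |d| ≤ X by O(X(log X)^{b−1+ε}), where
$$b=\operatorname{avg}_{\gamma\in\Gamma}T(\gamma),\qquad T(\gamma)=\sum_{i\in W,\ \gamma i=i}\frac1{o(\gamma,i)}.$$
This is enough whenever b<1.

**Lifting.** The map φ_x mod M_W is unramified outside e, so there are finitely many possibilities for it. Twisting by this map, x lifts to a rational point on one of finitely many covers C′→C defined over ℚ. Each is geometrically isomorphic to Y₀/M_W. If that curve has genus at least 2, Faltings's theorem leaves finitely many x.

Below, u and c denote the numbers of fixed points and of cycles of γ on W.

### 6.2 The projective line

Take C=ℙ¹ and h=f. Then |𝓑| is even and at least 6. The group N/(1−γ)N is the 𝔽₂-vector space on the cycles of γ in 𝓑, modulo the sum of the cycles of odd length.

Suppose that |W| ≥ 3.

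- If γ has an odd cycle outside W, then T(γ) ≤ u·2^{1−c} ≤ 1.
- Otherwise W contains an even number of odd cycles, and T(γ) ≤ u·2^{2−c}. This bound exceeds 1 only if u=c ≤ 3. That would force |W| ≤ 2 or exactly three odd cycles. So again T(γ) ≤ 1.

For γ=1 the same bounds give T(1) ≤ 3/4. Hence b<1.

Suppose now that |W| ≤ 2. The curve Y₀/M_W is the maximal abelian cover of ℙ¹ of exponent 2 branched in 𝓑∖W. By the Riemann–Hurwitz formula it has genus at least 2, unless |𝓑|=6 and |W|=2.

In that last case x lifts to one of finitely many curves C′ of genus one. The geometric deck group of C′→ℙ¹ is 𝔽₂⁴/⟨(1,1,1,1)⟩ ≅ 𝔽₂³, and Galois acts on it through S₄.

### 6.3 The remaining curves of genus one

Apply §6.1 again, now to C′ and the pullback of f. The new set 𝓑 consists of two fibres of eight points each.

If the new W is not all of 𝓑, then Y₀/M_W is a ramified cover of C′. It has genus at least 2, and we are done.

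Suppose that W=𝓑. Since [N:N₀]=4, we have T(γ) ≤ u·2^{4−c}. If u>0, then γ preserves both fibres. It acts on each as an affine map of 𝔽₂³ whose linear part has order at most 4.

On a fibre with a fixed point, the numbers of fixed points and cycles are (2,4), (4,6) or (8,8). A fibre without a fixed point has at least two cycles, because AGL₃(𝔽₂)⊂GL₄(𝔽₂) has no element of order 8. In every combination, u·2^{4−c} ≤ 1/2. So b ≤ 1/2, and Theorem 3 follows. ∎

## 7. Proof of Theorem 4

Given a surjection G_ℚ→P, pair it with the cyclotomic character ρ modulo |P|. The image is one of finitely many subgroups G⊂P×(ℤ/|P|)^× that surject onto both factors. Fix G, and put N=G∩P.

Let 𝓛₁ be the set of pairs (g,(h,u))∈N×G such that g has index a and hgh^{−1}=g^u. Let 𝓛₂=N×G.

An element g of least index has prime order ℓ, since otherwise a nontrivial power of it would have more cycles. Conjugation by h acts on the Sylow subgroup P_ℓ with ℓ-power order. So hgh^{−1}=g^u holds exactly when u≡1 mod ℓ and h centralizes g.

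The map G→P_ℓ×𝔽_ℓ^× is surjective, because the two factors have coprime orders. The proportion of admissible (h,u) is therefore 1/((ℓ−1)|g^P|), where g^P is the conjugacy class of g. The ℓ−1 generators of ⟨g⟩ are pairwise non-conjugate. Summing over g gives b₁ ≤ b.

Let m₁ be the product of the primes p∤e whose inertia generator has index a. Let m₂ be the product of the other ramified primes p∤e. The tame discriminant formula gives m₁^a m₂^{a+1} ≤ X.

For 2^j ≤ m₂<2^{j+1}, apply Theorem 5 with X₁=(2^{−j(a+1)}X)^{1/a} and X₂=2^{j+1}. The total is
$$\ll X^{1/a}(\log X)^{b-1+\varepsilon}\sum_{j\ge0}2^{-j/a}(j+2)^{|N|},$$
and the series converges. ∎

## References

[ABS] L. Alpöge, M. Bhargava, A. Shnidman, *A positive proportion of cubic fields are not monogenic yet have no local obstruction to being so*, Math. Ann. 391 (2025); and the companion paper on quartic fields (2024).

[AN] Z. S. Aygin, K. D. Nguyen, *Monogenic pure cubics*, arXiv:2009.02442.

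[BD] T. Browning, R. Dietmann, *Solubility of Fermat equations*, Contemp. Math. 493 (2009), 99–106.

[DG] H. Darmon, A. Granville, *On the equations z^m=F(x,y) and Ax^p+By^q=Cz^r*, Bull. London Math. Soc. 27 (1995).

[DM] R. Dietmann, O. Marmon, *Random Thue and Fermat equations*, Acta Arith. 167 (2015), 189–200.

[Gr] A. Granville, *Rational and integral points on quadratic twists of a given hyperelliptic curve*, IMRN (2007).

[HT] R. R. Hall, G. Tenenbaum, *Divisors*, Cambridge University Press, 1988.

[Kl] J. Klüners, *The asymptotics of nilpotent Galois groups*, Acta Arith. 204 (2022).

[KLN] J. König, F. Legrand, D. Neftin, *On the local behavior of specializations of function field extensions*, IMRN (2019).

[KM] J. Klüners, G. Malle, *Counting nilpotent Galois extensions*, J. Reine Angew. Math. 572 (2004).

[KP] P. Koymans, C. Pagano, *On Malle's conjecture for nilpotent groups*, arXiv:2103.17223.

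[KPSS] P. Koymans, R. Paterson, T. Santens, A. Shute, *Local solubility of generalised Fermat equations*, arXiv:2501.17619.

[LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in *Algebraic Number Fields*, Academic Press, 1977.

[LOS] R. J. Lemke Oliver, A. Smith, *Faithful Artin induction and the Chebotarev density theorem*, arXiv:2405.08383.

[ND] K.-H. Nguyen-Dang, *Eisenstein-prime obstruction sieve for monogenicity*, arXiv:2602.10488.

[Sm] A. Smith, *The distribution of ℓ^∞-Selmer groups in degree ℓ twist families I, II*.

[SS] D. Scofield, H. Smith, *Prime splitting and common N-index divisors in radical extensions: part p=2*, arXiv preprint, December 2025.

[St] H. M. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).

[We] J. Westlund, *On the fundamental number of the algebraic number-field k(m^{1/p})*, Trans. Amer. Math. Soc. 11 (1910).
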